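\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\End}{End}
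\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

\title[Polynomial bounds on endomorphism rings]{Polynomial bounds on endomorphism rings of abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coleman's conjecture predicts that abelian varieties of given dimension over number fields of given degree have only finitely many endomorphism rings. We prove a strong form of its analogue over finite extensions of $\CC(t)$. In every dimension, the ring of endomorphisms commuting with monodromy has discriminant at most a fixed power of the degree of the field. The bound is independent of the height, the genus and the bad reduction. We deduce polynomial forms of the uniform isogeny and Frey--Mazur conjectures over these fields.
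\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an extension of $\CC(t)$ of finite degree $d$, and $A$ an abelian variety of dimension $g$ over $K$. Thus $K$ is the function field of a curve $B$, and the least possible $d$ is the gonality of $B$. Spread $A$ out to an abelian scheme over an open subset $B^\circ$. Let $H$ be the first integral homology group of a fibre, and $\Gamma\subseteq\mathrm{GL}(H)$ the monodromy group. We write $\End(A)$ for the ring of endomorphisms over $\bar K$. The discriminant of a subring of $\End(H)$ with $\ZZ$-basis $(x_i)$ is $|\det(\tr x_ix_j)|$.

Zarhin showed that a large Galois action on the $2$-torsion of a hyperelliptic Jacobian forces its endomorphism ring to be $\ZZ$ \cite{Zar00}. Goodman found restrictions that need only one Galois element of large prime order \cite{Goo}. These constrain the ring at a single prime. For instance, \cite[Theorem 1.3]{Goo} allows every real quadratic order $\ZZ[\frac{1+r\sqrt D}{2}]$ with $D\equiv5 \bmod 8$ and $r$ odd. Coleman's conjecture \cite{BFGR} asserts that only finitely many rings occur over number fields of bounded degree. It implies uniform bounds for isogenies and torsion \cite{Rem}. The estimates of Masser and W\"ustholz \cite{MW} bound the discriminant, but depend on the height of the abelian variety.

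Over function fields, isogenies of elliptic curves are controlled by the gonality of modular curves \cite{Abr}, and Bakker and Tsimerman proved the Frey--Mazur conjecture for elliptic curves \cite{BT16}. In arbitrary dimension the closest results concern torsion. It was bounded in terms of $g$ and $d$ in \cite{BT18} for real multiplication, and recently by Looper and Yap in general \cite{LY}. Gao and Gu gave explicit bounds, which grow faster than exponentially in $d$ \cite{GG}.

We bound the endomorphism ring itself, and the bound is polynomial in $d$. Call $A$ \emph{non-unitary} if no non-zero $\Gamma$-stable subspace of $H_\CC$ carries a $\Gamma$-invariant positive definite Hermitian form. This holds if each simple factor of $A_{\bar K}$ either fails to have potentially good reduction at some place, or is non-isotrivial of dimension at most $3$. See Lemma \ref{nonunitary}.

\begin{theorem}\label{coleman}
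There is a constant $\kappa$, depending only on $g$, such that every non-unitary $A$ satisfies
$$\disc\End(A)\le(2d)^\kappa .$$
In particular, only finitely many rings $\End(A)$ arise in this way for given $g$ and $d$.
\end{theorem}

Some hypothesis is needed, since a constant factor may have complex multiplication by any order. The hypothesis serves only to identify the $K$-endomorphisms of $A$ with the ring $\End_\Gamma(H)$. The underlying result, proved in \S4, has no hypothesis.

\begin{theorem}\label{main}
There is a constant $\kappa$, depending only on $g$, such that for every $A$ the subrings $\ZZ[\Gamma]$ and $\End_\Gamma(H)$ of $\End(H)$ have discriminant at most $(2d)^\kappa$.
\end{theorem}

\begin{example}
Let $f\in K[x]$ be a quintic such that the Jacobian of $y^2=f(x)$ is non-isotrivial and has endomorphism ring $\ZZ[\frac{1+r\sqrt D}{2}]$. Then $r^2D\le(2d)^\kappa$.
\end{example}

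\begin{example}
A power of $d$ cannot be avoided. For a prime $p$, the function field of $X_0(p)$ has degree $p+1$ over $\CC(j)$ and carries a $p$-isogeny $E\to E'$. The ring $\End(E\times E')$ has discriminant $16p^2$.
\end{example}

Theorem \ref{main} also controls isogenies and torsion representations. Let $G_K$ be the absolute Galois group of $K$.

\begin{theorem}\label{tate}
There is a constant $\kappa$, depending only on $g$, with the following properties. Let $A$ and $A'$ be abelian varieties of dimension $g$ over $K$, with $A$ non-unitary.
\begin{enumerate}
\item If $A$ and $A'$ are $K$-isogenous, there is a $K$-isogeny $A\to A'$ of degree at most $(2d)^\kappa$.
\item For every prime $l>(2d)^\kappa$, the $G_K$-module $A[l]$ is semisimple and
$$\Hom_K(A,A')\otimes\FF_l=\Hom_{G_K}(A[l],A'[l]).$$
\end{enumerate}
In particular, for such $l$, if $A[l]\cong A'[l]$ then $A$ and $A'$ are $K$-isogenous. Moreover, $A[l]$ is irreducible if and only if $\End_K(A)\otimes\FF_l$ is a field.
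\end{theorem}

The last assertion is a uniform converse, over $K$, to the criterion of \cite[Proposition 2.2]{Goo}.

\begin{remark}
We do not compute $\kappa$, and we do not prove Coleman's conjecture over number fields. There is one arithmetic consequence. A curve over a number field with infinitely many points of degree at most $e$ has gonality at most $2e$ \cite{Fre}. Hence the generic endomorphism ring of a non-unitary family over such a curve has discriminant at most $(4e)^\kappa$.
\end{remark}

The proof has three parts. In \S2 we show that a curve which carries a flat section, and meets a given locus often enough, lies in a subvariety of small degree whose monodromy is constrained by that section. In \S3 we use this to count principally polarised abelian varieties with the same rational monodromy as $A^3$. A mass formula then bounds the discriminant in terms of the height. In \S4 we remove the height. By Arakelov's inequality, $B$ has many cusps or many ramification points over $\PP^1$, so \S2 applies once more.

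The auxiliary sections of \S2 follow the pattern of the $G$-function method \cite{Bom} and of Bost's algebraicity criteria \cite{Bos}. Detecting gonality through incidence with a diagonal is an idea used in \cite{BT16,BT18}. Counting polarised varieties in an isogeny class was used for elliptic curves by Turcas \cite{Tur}, to deduce Serre's uniformity from the Bombieri--Lang conjecture. Comparisons between volume and discriminant like Lemma \ref{mass} appear in \cite{EMV}.

Throughout, $c$ denotes a positive constant which may change from line to line. For $R\ge2$ we write $x\prec R$ to mean $x\le R^c$. In \S2 these constants depend only on the data fixed in its first paragraph. Elsewhere they depend only on $g$.

\section{Flat sections on curves with many marked points}

We fix a smooth connected complex projective variety $\bar\cX$, a very ample line bundle $L$, a simple normal crossings divisor $\partial$ with complement $\cX$, and a complex local system $\EE$ on $\cX$. We assume that $\EE$ has unipotent local monodromy along $\partial$, and that every subgroup of its monodromy group has connected Zariski closure.

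Let $\mathcal E$ be Deligne's canonical extension of $\EE$ \cite{Del70}. For unipotent local monodromy, this extension is exact and commutes with tensor operations and pull-back. Its determinant is numerically trivial, and single-valued flat sections extend to it.

\begin{definition}
A \emph{marking of size $M\ge2$} consists of
\begin{enumerate}
\item a non-zero ideal sheaf $\cI$ on $\bar\cX$ such that $\cI\otimes L^M$ is globally generated;
\item a Zariski open subset $\Xi^\circ$ of the exceptional divisor $\Xi$ of the blow-up of $\cI$, with an analytic neighbourhood $\mathcal U$ such that $\mathcal U\setminus\Xi\subseteq\cX$;
\item a local subsystem $\EE'\subseteq\EE$ on $\mathcal U\setminus\Xi$, with trivial monodromy near each point of $\Xi^\circ$.
\end{enumerate}
A \emph{marked curve} consists of a non-constant map $f:Y\to\bar\cX$ from a smooth connected projective curve, with image not contained in $\partial\cup V(\cI)$, a flat section $\varphi$ of $\EE$ over $f^{-1}(\cX)$, and a set of at least $\deg(f^*L)/M$ \emph{marked points} of $Y$. Each marked point is required to lift to $\Xi^\circ$, and $\varphi$ is required to lie in $\EE'$ near it.
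\end{definition}

We shall use two markings.

\begin{example}[Diagonal marking]\label{diagonal}
Suppose $\cX=W\times W$, $\bar\cX=\bar W\times\bar W$ and $\EE=\pr_1^*\FF\oplus\pr_2^*\FF$ for a local system $\FF$ on $W$. Take for $\cI$ the ideal of the diagonal, for $\Xi^\circ$ the part of $\Xi$ above $W$, and for $\EE'$ the graph of parallel transport. This is a marking of size $M$ for every $M\ge c$.
\end{example}

\begin{example}[Boundary marking]\label{boundary}
Choose some components $\partial_j$ of $\partial$, with local equations $t_j$ and logarithms of monodromy $N_j$. Choose positive integers $a_j$ with product $a$. Take for $\cI$ the ideal generated by the $t_j^{a/a_j}$. Take for $\Xi^\circ$ the points of $\Xi$ at which each $t_j^{a/a_j}$ generates $\cI$, and which lie above no other component of $\partial$. Put $\EE'=\ker\sum a_jN_j$. Along a small loop near a point of $\Xi^\circ$ the winding numbers of the $t_j$ are proportional to the $a_j$, so the loop acts trivially on $\EE'$. This is a marking of size $M$ for every $M\ge ca$.
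\end{example}

Fix a marking of size $M$. Let $Z\not\subseteq\partial\cup V(\cI)$ be an irreducible closed subvariety of dimension $k\ge1$, and $Z^\circ$ the smooth locus of $Z\setminus(\partial\cup V(\cI))$. Let $G_Z$ be the Zariski closure of the monodromy group of $\EE$ on $Z^\circ$, viewed as a local system of groups. We say that $Z$ \emph{carries} a marked curve if $f(Y)$ lies in $Z$ and meets $Z^\circ$. We say that $Z$ is \emph{adapted} to the curve if, in addition, the whole orbit $G_Z\varphi$ lies in $\EE'$ near some marked point.

Our aim is to find adapted subvarieties of small degree. This requires two lemmas. Put $R=M\deg Z$, and let $Z^\nu$ be the normalisation of the strict transform of $Z$. The line bundle $\cI L^{M+1}$ is very ample on the blow-up. Writing the pull-back of $\Xi$ to $Z^\nu$ as $\sum m_EE$, B\'ezout's theorem therefore gives $\sum m_E\prec R$. Let $\mathcal S_e=\mathrm{Sym}^e(\mathcal E^\vee\oplus\mathcal O)$ be the bundle of polynomial functions of degree at most $e$ on the fibres of $\mathcal E$.

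\begin{lemma}\label{conditions}
Let $E$ be one of the above components. Let $\bS$ be a flat quotient of $\mathcal S_e$ on $Z^\circ$. Let $\bS'$ be a flat quotient of $\bS$ of rank $r'$, defined on a punctured neighbourhood of a dense Zariski open subset of $E$, with trivial monodromy around $E$. Let $\delta\ge1$ and $T\ge\max(\delta,r')$ be integers.

Then the global sections of $\mathcal S_e\otimes L^\delta$ whose image in $\bS'\otimes L^\delta$ vanishes to order at least $m_ET$ along $E$ form a subspace of codimension at most $R^cr'T^k$.
\end{lemma}

\begin{proof}
Put $m=m_E$. The case $k=1$ is clear, so let $k\ge2$. Choose a section $s$ of $L$ which does not vanish identically on $E$. Choose ratios $t,y_1,\dots,y_{k-1}$ of sections of $L^{M+1}$, regular at the generic point of $E$, such that $t$ generates $\cI$ there and the $y_i$ are algebraically independent on $E$. By B\'ezout's theorem there is a polynomial
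$$P=t^a\bigl(P_0(y)+tP_1(y,t)\bigr),\qquad a\ge1,\quad P_0\ne0,$$
of degree $p\prec R$, such that $(y,t)$ makes an open subset of $Z^\circ\setminus\{s=0\}$ a finite \'etale cover of $\{P\ne0\}$ of degree $\prec R$.

Let $\eta$ be a general point of $E$. Near $\eta$ we have coordinates $(y,\tau)$ with $\tau^m=t$. For a global section $F$, expand the image of $F/s^\delta$ in a flat frame of $\bS'$ as $\sum_{j\ge0}F_j(y)\tau^j$. We claim that a non-zero $F_j$ vanishes at $\eta$ to order at most $R^c(\delta+j+r')$. Given this, each of the $mT$ equations $F_j=0$ with $j<mT$ amounts to at most $r'(R^cT)^{k-1}$ linear conditions, which proves the lemma.

To prove the claim, restrict $y$ to a general line through $y(\eta)$, and pull the cover back by $t=\tau^m$. The sheet through $\eta$ then extends without branching across $\tau=0$, away from the zeros of $P_0$. Let $C^\circ$ be the connected component of $\tau=0$ through $\eta$. It is a finite \'etale cover, of degree $\prec R$, of the line with the zeros of $P_0$ removed. So its genus and number of punctures are $\prec R$. Since $\bS$ is defined on a whole punctured neighbourhood of $C^\circ$, its quotient $\bS'$ extends to a local system near $C^\circ$. The coefficient $F_j$ continues to a holomorphic section of $\bS'$ on $C^\circ$.

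Consider a puncture. Let $w$ be an affine coordinate on the projective line centred at its image, and $q\prec R$ the ramification index there. For small $\epsilon$, the polynomial $P$ has no zero with $0<|w|<\epsilon$ and $0<|t|<\epsilon|w|^p$. Substitute
$$w=u^{mq},\qquad\tau=u^{pq}\sigma,\qquad\text{so that}\quad t=w^p\sigma^m .$$
Our sheet becomes single-valued on a product of punctured discs in $(u,\sigma)$. For fixed $\sigma\ne0$, the variable $u$ parametrises a branch of a curve of degree $\prec R$ in $Z$, so $s$ vanishes at $u=0$ to order $\prec R$. Hence the image of $F/s^\delta$ has a pole of order at most $R^c\delta$ along $u=0$, relative to the canonical extension of $\bS'$. The same then holds for its coefficient of $\sigma^j$, which is $u^{pqj}F_j$.

Extend $\bS'$ to the smooth completion of $C^\circ$ so that the eigenvalues of the residues lie in $[0,1)$. We have shown that $F_j$ is a meromorphic section with at most $R^c(\delta+j)$ poles, counted with multiplicity. Let $n$ be the degree of the line subbundle it generates. Let $\rho\le r'$ be the rank of the flat subbundle it generates, which has degree at most $0$. The Wronskian of $F_j$ gives
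$$\rho n\le\tbinom{\rho}{2}\,|\chi(C^\circ)|.$$
Thus $n\le R^cr'$, and $F_j$ has at most $R^c(\delta+j+r')$ zeros. This proves the claim.
\end{proof}

A $G_Z$-stable subvariety of one fibre of $\EE$ over $Z^\circ$ determines one in every fibre, by parallel transport. We use the same letter for all of them.

\begin{lemma}\label{auxiliary}
Let $\Omega$ be an irreducible $G_Z$-stable closed subvariety of a fibre of $\EE$. There are a proper closed subset $Z'\subset Z$ of degree $\prec R$, and a proper $G_Z$-stable subset $\Omega'\subset\Omega$ cut out by polynomials of degree $\prec R$, with the following property.

Suppose $Z$ carries a marked curve with $\varphi\in\Omega$ and is not adapted to it. Then $f(Y)\subseteq Z'$ or $\varphi\in\Omega'$.
\end{lemma}

\begin{proof}
We first choose some vector fields. The variety $Z$ is generically cut out by forms of degree at most $\deg Z$, and a fixed twist of $T_{\bar\cX}(-\log\partial)$ is globally generated. Cramer's rule therefore gives sections $\xi_1,\dots,\xi_k$ of $T_{\bar\cX}(-\log\partial)\otimes L^b$, with $b\prec R$, which are tangent to $Z$ and generically span its tangent space. After multiplying them by a section of $\cI\otimes L^M$ which is non-zero on $Z$, we may assume that they preserve $\cI$. They then lift to the strict transform of $Z$, and to $Z^\nu$, because derivations extend to the normalisation in characteristic zero \cite{Sei}.

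Next we construct an auxiliary section. Call a component $E$ \emph{relevant} if it meets $\Xi^\circ$ and $\Omega\not\subseteq\EE'$ near $E\cap\Xi^\circ$. Let $\bS$ be the local system of polynomial functions of degree at most $e$ on $\Omega$, and $r=r(e)$ its rank. For relevant $E$, let $\bS'_E$ be its quotient given by restriction to $\Omega\cap\EE'$. Multiplying by a linear form which vanishes on $\EE'$ but not on $\Omega$ shows that $\bS_E'$ has rank at most $r(e)-r(e-1)$.

Let $0<\epsilon<\frac12$. Since $r(e)\le(e+1)^{\operatorname{rank}\EE}$, we may choose $1\le e\prec1/\epsilon$ with
$$r(e)-r(e-1)\le\epsilon\,r(e).$$
Fix a constant $c_0$ such that $\mathcal S_1\otimes L^{c_0}$ is globally generated, and put
$$\delta=2c_0e+r(b+1),\qquad T=3M\delta .$$
Take $r$ sections of $\mathcal S_e\otimes L^{c_0e}$ which generically form a basis of $\bS$, and multiply them by monomials in $k+1$ general sections of $L$. This shows that the global sections of $\mathcal S_e\otimes L^\delta$ span a space of sections of $\bS\otimes L^\delta$ of dimension at least $r(\delta/2)^k/k!$. By Lemma \ref{conditions}, vanishing in $\bS_E'$ to order $m_ET$ along every relevant $E$ imposes at most $\epsilon R^cr\delta^k$ conditions. So for a suitable $\epsilon$ with $1/\epsilon\prec R$, some section $F$ satisfies these conditions and has non-zero image in $\bS\otimes L^\delta$. Note that $e,r,\delta\prec R$.

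Fix a section $s$ of $L$ which is non-zero on $Z$. For a section $F'$ of $\mathcal S_e\otimes L^n$ put
$$D_iF'=s^{n+1}\nabla_{\xi_i}(F'/s^n),$$
a global section of $\mathcal S_e\otimes L^{n+b+1}$. If $D$ is a word of length at most $r$ in the $D_i$, then $DF$ is a section of $\mathcal S_e\otimes L^n$ with $n\le2\delta$.

Now take a marked curve as in the statement. We claim that $(DF)(\varphi)=0$ on $Y$ for all these words. Lift $Y$ to $Z^\nu$, and let $z$ be the image of a marked point. As $Z^\nu$ is normal, $z$ has arbitrarily small neighbourhoods meeting $Z^\circ$ in a connected set. Since $G_Z\varphi\subseteq\Omega$ and $Z$ is not adapted, every component $E$ through $z$ is therefore relevant. Moreover $\varphi$ extends to a single-valued flat section near $z$, away from $\Xi$, with values in $\Omega\cap\EE'$. So $F(\varphi)$ vanishes to order $m_ET$ along every $E$ through $z$. By normality, $F(\varphi)$ lies in $\cI^T$ near $z$. The $\xi_i$ preserve this ideal and $\varphi$ is flat, so $(DF)(\varphi)$ lies in it too.

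On $Y$, then, $(DF)(\varphi)$ is a regular section of a line bundle of degree at most $2\delta\deg f^*L$, which vanishes to order at least $T$ at each marked point. That gives at least $3\delta\deg f^*L$ zeros, which proves the claim.

Finally, consider the span in $\bS$ of the $DF$ over the meromorphic functions on $Z^\circ$, with $L$ trivialised by $s$. As the allowed length of $D$ increases, this span stabilises within $r$ steps. It is then stable under the connection, so it comes from a non-zero local subsystem $\mathbb T\subseteq\bS$. Let $\Omega'$ be the common zero set of the functions in $\mathbb T$.

Choose a basis of the span among the $DF$. On a normal crossings compactification of $Z^\circ$ mapping to $Z$, their wedge product is a non-zero section of $\det\mathbb T\otimes L^n$ with $n\le2\delta r$. As $\det\mathbb T$ is numerically trivial, the closure $Z'$ of its zero set in $Z^\circ$ has degree at most $2\delta r\deg Z\prec R$. If $f(Y)\not\subseteq Z'$, the $DF$ span $\mathbb T$ at a general point of $Y$, and the claim gives $\varphi\in\Omega'$.
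\end{proof}

\begin{proposition}\label{key}
For any marking of size $M$ there is a finite set of irreducible subvarieties of $\bar\cX$, of total degree $\prec M$, such that every marked curve has one of them adapted to it.
\end{proposition}

\begin{proof}
Fix $Z$. Apply Lemma \ref{auxiliary} with $\Omega$ the whole fibre, then with $\Omega$ each irreducible component of $\Omega'$, and so on. These components are stable because $G_Z$ is connected. The process ends after at most $\operatorname{rank}\EE+1$ rounds, and by B\'ezout's theorem the number of varieties $\Omega$ used is $\prec M\deg Z$. Take the union of all the resulting sets $Z'$ with a hypersurface section of degree $\prec 2\deg Z$ containing the singular locus of $Z$. This is a proper closed subset of $Z$ of degree $\prec M\deg Z$. It contains every marked curve in $Z$ to which $Z$ is not adapted.

Start with $Z=\bar\cX$, and repeat the construction on each component of this subset which contains a marked curve. After at most $\dim\cX$ rounds no curves remain. The varieties met along the way form the required set.
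\end{proof}

\section{Upper bounds in terms of the height}

We begin with some linear algebra. For a semisimple subalgebra $\fA\subseteq\End(H_\QQ)$, let $\fA^c$ be its centraliser and $\Delta(\fA)$ the discriminant of $\fA\cap\End(H)$. Let $P_\fA$ be the orthogonal projection onto $\fA$ for the trace form. This form is unimodular on $\End(H)$, so $\Delta(\fA)$ is the index of $\fA\cap\End(H)$ in $P_\fA(\End(H))$. Hence each of $\Delta(\fA)$ and the denominator of $P_\fA$ is at most a fixed power of the other.

On each simple factor of $\fA$, the trace on $H$ and the trace of the regular representation differ by a rational factor of bounded height. Let $(a_i)$ be a basis of an order in $\fA$, and $(a_i^*)$ the dual basis for the regular trace. The denominators of the $a_i^*$ are then at most $c$ times the discriminant of the order. For $y\in\fA$ we have
\begin{equation}\label{casimir}
\sum a_ia_i^*=1,\qquad\sum a_i\otimes a_i^*=\sum a_i^*\otimes a_i,\qquad\sum ya_i\otimes a_i^*=\sum a_i\otimes a_i^*y,
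\end{equation}
as one checks on a matrix algebra.

\begin{lemma}\label{centraliser}
We have $\Delta(\fA^c)\prec2\Delta(\fA)$. If $\fA_1$ and $\fA_2$ are commuting semisimple subalgebras, then $\Delta(\fA_1^c\cap\fA_2^c)\prec2\Delta(\fA_1)\Delta(\fA_2)$.
\end{lemma}

\begin{proof}
By \eqref{casimir}, the map $x\mapsto\sum a_ixa_i^*$ is a self-adjoint projection onto $\fA^c$, so it equals $P_{\fA^c}$. This gives the first bound. The projections attached in this way to $\fA_1$ and $\fA_2$ commute. Their product is the projection onto $\fA_1^c\cap\fA_2^c$, which gives the second.
\end{proof}

The action of $\Gamma$ on $H_\QQ$ is semisimple \cite[4.2.6]{Del71}, so the above applies to $\QQ[\Gamma]$.

\begin{lemma}\label{reduction}
There are an extension $K'/K$ of degree at most $c$ and a principally polarised abelian variety $\tilde A$ over $K'$ with level $3$ structure, isogenous to $A^{16g}$, whose lattice $\tilde H$ and monodromy group $\tilde\Gamma$ satisfy
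$$\disc\ZZ[\Gamma],\ \disc\End_\Gamma(H)\ \prec\ 2\disc\End_{\tilde\Gamma}(\tilde H).$$
\end{lemma}

\begin{proof}
The left module $\QQ[\Gamma]$ is a direct summand of $\End(H_\QQ)\cong H_\QQ^{2g}$. Hence $\ZZ[\Gamma]$ is a direct summand of the lattice of some $A_1$ isogenous to $A^{2g}$. By Zarhin's trick \cite{Zar85}, $\tilde A=(A_1\times A_1^\vee)^4$ has a principal polarisation. Put $K'=K(\tilde A[3])$.

The projection of $\End(\tilde H_\QQ)$ onto its $\Gamma$-invariants is the projection onto the $\tilde\Gamma$-invariants followed by an average over $\Gamma/\tilde\Gamma$. It preserves the direct summand $\End(\ZZ[\Gamma])\otimes\QQ$. The ring of invariants in $\End(\ZZ[\Gamma])$ is the opposite ring of $\ZZ[\Gamma]$, so the first bound follows by comparing denominators. The second then follows from Lemma \ref{centraliser}.
\end{proof}

Let $X$ be the moduli space of principally polarised complex abelian varieties of dimension $g$ with symplectic level $3$ structure. The Hodge bundle $\lambda$ is ample on its Baily--Borel compactification $X^*$. Fix a projective simple normal crossings compactification $\bar X\to X^*$ and a very ample $L$ on it. Let $f:B\to\bar X$ be a curve meeting $X$. The \emph{height} of the corresponding abelian variety is $h=\deg f^*\lambda$. For some $a>0$ the bundle $\lambda^a\otimes L^{-1}$ has no base point in $X$, so
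\begin{equation}\label{degree}
\deg f^*L\le ch .
\end{equation}

We recall some standard facts about a principally polarised abelian scheme with level $3$ structure over a smooth connected variety. Let $\Gamma(3)\subset\Sp(H)$ be the principal congruence subgroup. It is neat, so each of its subgroups has connected Zariski closure, and local monodromy at infinity is unipotent. The Zariski closure $G$ of the monodromy group is semisimple, and the monodromy invariants in any tensor construction form a constant Hodge structure \cite[\S\S4.1--4.2]{Del71}. At every point the Hodge structure normalises $G$, and the period map takes values in one orbit of $G(\RR)^+$ \cite{And,Moo}. Holomorphic maps from smooth varieties to $X$ are algebraic \cite{Bor}.

Let $\dagger$ denote the adjoint for the polarisation. If a $\dagger$-stable semisimple subalgebra of $\End(H_\QQ)$ is normalised by the Hodge structure, then its centre has type $(0,0)$. So $\dagger$ acts on the centre as complex conjugation.

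Suppose now that $A$ is given by a curve $f$ as above, and fix a base point $b_0\in B^\circ=f^{-1}(X)$. Put
$$\fo=\End_\Gamma(H),\qquad\Delta=\disc\fo,\qquad\fB=\QQ[\Gamma].$$
We shall construct many abelian varieties with the same rational monodromy as $A^3$. Let $U$ be the algebraic group of $u\in M_3(\fo_\QQ)$ with $u^\dagger u=1$ and $\Nrd u=1$. It is a product of restrictions of scalars of special orthogonal, special unitary and symplectic groups, and is connected and semisimple. Let $\cK\subset U(\mathbb A_f)$ consist of the elements lying in $1+3M_3(\fo\otimes\hat\ZZ)$.

Let $J$ be the complex structure on $H_\RR^3$ at $b_0$. Let $\cD_U$ be the set of $J'$ in the Siegel space of $H_\RR^3$ such that $J'J^{-1}$ commutes with $\fB$. This set is the $U(\RR)$-orbit of $J$. Indeed, it contains that orbit. Conversely, write $J'=e^xJe^{-x}$, where $x^\dagger=-x$ and $x$ anticommutes with $J$. If $J'J^{-1}=e^{2x}$ commutes with $\fB$, then so does $x$, and the reduced trace of $x$ vanishes because $JxJ^{-1}=-x$. As the Hodge structure normalises $U$, the orbit is a Hermitian symmetric subdomain, possibly a point. Put
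$$\Sh=U(\QQ)\backslash\cD_U\times U(\mathbb A_f)/\cK .$$

A point $[J',u]$ of $\Sh$ gives a lattice $H'=uH^3$ with a complex structure, a principal polarisation, a level $3$ structure and an action of $\fB$ on $H'_\QQ$. \emph{These data determine the point.} Indeed, an isomorphism between the data of $[J',u]$ and $[J'',u']$ is a unitary $w\in M_3(\fo_\QQ)$ such that $u'^{-1}wu$ is integral and congruent to $1$ modulo $3$. Then $\Nrd w$ is a unit with all absolute values $1$, hence a root of unity. It is congruent to $1$ modulo $3$, so it equals $1$, and $w\in U(\QQ)$.

Let $X'$ be the analogue of $X$ in dimension $3g$. Forgetting $\fB$ gives an algebraic map $\Sh\to X'$ which is a local immersion. Embed $X'^*$ in projective space by a fixed power of $\lambda$.

\begin{lemma}\label{mass}
The preimage in $\Sh$ of a general linear subspace of codimension $\dim\cD_U$ is finite and has at least $\Delta/c$ points.
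\end{lemma}

\begin{proof}
By \cite{Mum}, the number of points is a fixed multiple of the integral of the top power of the Chern form of $\lambda$. It is therefore at least $\vol(\Sh)/c$, where the volume is taken for the Siegel metric.

Let $\mathfrak u=\operatorname{Lie}U\cap M_3(\fo)$. A generator of $\det\mathfrak u$ defines measures on $U(\RR)$ and on each $U(\QQ_p)$, whose product is the Tamagawa measure. The measure on $U(\RR)$ is the Riemannian measure of the Hodge norm divided by the covolume of $\mathfrak u$. Hence
$$\vol(\Sh)\ \ge\ \frac{\tau(U)\operatorname{covol}(\mathfrak u)}{c\,\vol(\cK_\infty)\prod_p\vol(\cK_p)},$$
where $\cK_\infty$ is the stabiliser of $J$, with its Riemannian volume. This volume is at most $c$, since $\cK_\infty$ is an algebraic subgroup of bounded degree in a compact unitary group. We have $\tau(U)\ge1$, because the Tamagawa number is $1$ for a simply connected factor and $2$ for a special orthogonal factor \cite{Kot,Wei}.

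The square of the covolume of $\mathfrak u$ is the absolute value of the determinant of its trace form. For this form, $\mathfrak u$ is the orthogonal sum of an integral lattice of diagonal matrices and three copies of $\fo$ with the form $-2\tr(xy^\dagger)$. Thus $\operatorname{covol}(\mathfrak u)\ge\Delta^{3/2}$.

If $p\nmid6\Delta$, then $\fo\otimes\ZZ_p$ is a separable algebra and $U$ is a semisimple group scheme over $\ZZ_p$. In that case $\vol(\cK_p)=p^{-\dim U}|U(\FF_p)|\le1+c/p^2$.

For any odd $p$, the exponential identifies $p\mathfrak u\otimes\ZZ_p$ with the principal congruence subgroup of level $p$, which therefore has volume $p^{-\dim U}$. The special fibre of the closure of $U$ in $M_3(\fo\otimes\ZZ_p)$ has dimension $\dim U$ and bounded degree, so it has at most $cp^{\dim U}$ rational points. Hence $\vol(\cK_p)\le c$. The same bound holds for $p=2$, using level $4$.

Altogether $\prod_p\vol(\cK_p)\le c^{1+\omega(\Delta)}\le c\Delta^{1/2}$, where $\omega$ counts prime divisors. The lemma follows.
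\end{proof}

\begin{theorem}\label{height}
Let $A$ be principally polarised with level $3$ structure, and of height $h$. Then $\disc\ZZ[\Gamma]\prec h+2$.
\end{theorem}

\begin{proof}
The height is additive, invariant under isogeny, and multiplied by the degree under base extension. So by Lemma \ref{reduction} it suffices to prove $\Delta\prec h+2$ in every dimension. This is clear if $f$ is constant. Otherwise we may replace $B$ by the normalisation of its image. This does not increase $h$, and it changes neither $G$ nor $\fo$.

Let $Y$ be the normalisation of a general member of $|f^*L\boxtimes f^*L|$ on $B\times B$. It is irreducible and has degree $\prec h+2$ by \eqref{degree}. By the Lefschetz theorem for quasi-projective varieties \cite{GM}, its monodromy group is $\Gamma\times\Gamma$. It meets the diagonal at a point $(b_0,b_0)$ with $b_0\in B^\circ$. Form $\Sh$ with this base point, put $x_0=f(b_0)$, and let $\Lambda$ be a linear subspace as in Lemma \ref{mass}. We must show that the number of points of $\Sh$ above $\Lambda$ is $\prec h+2$.

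Take such a point $[vJv^{-1},u]$, with $v\in U(\RR)$. Both $u$ and $v$ commute with $\Gamma$. So $H'=uH^3$ is a local system on $B^\circ$, and conjugating the Hodge structures of $A^3$ by $v$ makes it the homology of a principally polarised abelian scheme with level $3$ structure. This gives a map $f':B\to\bar X'$ of height $3h$.

Apply Example \ref{diagonal} with $W=X\times X'$, taking for $\FF$ the sum of $(8g)^2$ copies of the universal local system $\End(H\oplus H')_\CC$. Let $\psi$ be a tuple spanning $\End_\Gamma(H\oplus H')$. Map $Y$ to $\bar W\times\bar W$ using $(f,f')$ on each factor. With the section $(\psi,\psi)$ and a single marked point above $(b_0,b_0)$, it becomes a marked curve. The size of the marking is $\prec h+2$ and can be taken independent of the point of $\Sh$. Proposition \ref{key} thus provides one set of subvarieties $Z$, of total degree $\prec h+2$, which serves for all these curves.

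For each $Z$, let $\Sigma_Z\subseteq Z^\nu$ consist of the points lying above some $((x_0,x'),(x_0,x'))$ with $x'\in X'\cap\Lambda$. It is Zariski open in an intersection of divisors from an ample base point free linear system of degree $\prec h+2$. By B\'ezout's theorem, the number of its connected components is $\prec h+2$. To each of our points of $\Sh$ we assign an adapted $Z$ and the component of $\Sigma_Z$ containing the marked point. It remains to show that this assignment is injective.

As $Z^\nu$ is normal, $G_Z$ extends to a local system on the part of $Z^\nu$ above $W\times W$. By continuity it is normalised by the Hodge structure at each point. On $\Sigma_Z$ define
$$\mathfrak C=\{\alpha\in\End(H\oplus H')_\QQ:\ \gamma\alpha\gamma^{-1}=\gamma'\alpha\gamma'^{-1}\text{ for all }(\gamma,\gamma')\in G_Z\}.$$
This is a local system of subalgebras. The two factors carry the same Hodge structure on $\Sigma_Z$, so $\mathfrak C$ and its centraliser are Hodge substructures at each point.

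At a marked point we have $\mathfrak C=\End_\Gamma(H\oplus H')_\QQ$. One inclusion holds because $Z$ is adapted, and the other because the monodromy of $Y$ contains $\Gamma\times1$. So the centraliser of $\mathfrak C$ there is the graph of the action $\fB\to\End(H'_\QQ)$.

Now follow a path in $\Sigma_Z$ from this point. The Hodge structure on $H$ stays constant, and the graph stays a Hodge substructure. Hence the complex structure on $H'_\RR$ stays in $\cD_U$. We obtain a path in $\Sh$ lying above $\Lambda$, which must be constant. If the path ends at the marked point of a second point of $\Sh$, the two points therefore give isomorphic data, including the action of $\fB$. So they are equal.
\end{proof}

\section{Upper bounds in terms of the degree}

We now use the map $\pi:B\to\PP^1$ of degree $d$. The first step enlarges $\Gamma$ to a group to which Theorem \ref{height} applies.

\begin{proposition}\label{hull}
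Let $A$ be given by a non-constant curve $f:B\to\bar X$, and put $\fo=\End_\Gamma(H)$. After replacing $B$ by a curve of degree at most $d^2$ over $\PP^1$, without changing $G$ or $\fo$, there is a group $\Gamma\subseteq\Gamma'\subseteq\Gamma(3)$ with the following properties:
\begin{enumerate}
\item its Zariski closure $G'$ is semisimple and normalised by the Hodge structure;
\item $\disc\ZZ[\Gamma']\prec2d$;
\item $G'$ has a connected normal $\QQ$-subgroup $G_1$ which centralises $\fo$ and satisfies $\dim(G\cap G_1)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $B$ by the normalisation of its image under $(f,\pi)$, we may assume that this map is birational onto its image. Let $S=B\setminus f^{-1}(X)$, and let $\rho$ be the number of ramification points of $\pi$ outside $S$. Arakelov's inequality \cite{Fal,Del87} states that $h\le\frac g2(2g_B-2+|S|)$, where $g_B$ is the genus of $B$. Together with the Riemann--Hurwitz formula and \eqref{degree}, it gives
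\begin{equation}\label{arakelov}
\deg f^*L\le cd(\rho+|S|).
\end{equation}
Let $\FF$ be the sum of $4g^2$ copies of the local system $\End(H_\CC)$ on $X$, and $\psi$ a tuple spanning $\fo$.

In each of the two cases below we find an adapted subvariety $Z$ of degree $\prec2d$, and take for $\Gamma'$ the monodromy group of a universal abelian scheme on $Z^\circ$. Then (1) holds. A general curve section of $Z$ has the same monodromy group and has height $\prec2d$, so (2) follows from Theorem \ref{height}. Only (3) will need proof.

Suppose first that $|S|\ge\rho$. By \eqref{arakelov}, the total order of contact of $B$ with the boundary is at most $cd|S|$. So at half or more of the points of $S$, the orders of contact $a_j$ with the boundary components sum to at most $cd$. The number of such tuples $(a_j)$ is $\prec2d$. Mark the points at which the most frequent tuple occurs. Then $(B,\psi)$ is a marked curve for a boundary marking of size $\prec2d$, as in Example \ref{boundary}. Proposition \ref{key} gives an adapted $Z\subseteq\bar X$.

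Let $N$ be the logarithm of the local monodromy on $H$ at a marked point where $G_Z\psi\subseteq\EE'$. It is non-zero, since $A$ has bad reduction there. By adaptedness $N$ commutes with $\gamma\fo\gamma^{-1}$ for all $\gamma\in G'$. So we may take for $G_1$ the smallest normal algebraic subgroup of $G'$ containing $\exp N$.

Suppose now that $\rho>|S|$. For each ramification point $b$, a branch of $B\times_{\PP^1}B$ other than the diagonal passes through $(b,b)$. Hence the normalisation $Y$ of some non-diagonal component has at least $\rho/d$ points above the diagonal of $B\setminus S$. Mark these points. The curve $Y$ has degree at most $d$ over each factor. So by \eqref{arakelov}, the pair $(Y,(\psi,\psi))$ is a marked curve for a diagonal marking on $X\times X$ of size $\prec2d$. Let $Z$ be adapted to it, of degree $\prec2d$. We use the abelian scheme from the first factor to define $\Gamma'$, and $Y$ will replace $B$.

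Take as base point a marked point at which the orbit condition holds. Regard $G_Z$ and the algebraic monodromy group $G_Y$ of $Y$ as subgroups of $\Sp(H)\times\Sp(H)$. Then $G'=\pr_1G_Z$ and $G_Y\subseteq G_Z\cap(G\times G)$. Let $G_*\subseteq G$ be the connected $\QQ$-subgroup generated by the elements $\gamma^{-1}\gamma'$ with $(\gamma,\gamma')\in G_Y$.

The group $G_*$ is non-trivial. Otherwise the identity of $H$ would extend to an isomorphism between the two local systems on $Y$. It would respect the Hodge structures at the base point, and hence everywhere. It would also respect the polarisations and level structures. Then $f\circ\pr_1=f\circ\pr_2$ on $Y$, contrary to the birationality of $(f,\pi)$.

Let $(\gamma,\gamma')\in G_Y$ and $(\beta,\beta')\in G_Z$. Writing a dot for the action by conjugation, adaptedness gives
$$\gamma\beta\cdot\psi=\gamma'\beta'\cdot\psi=\gamma'\beta\cdot\psi .$$
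Thus $\beta^{-1}\gamma^{-1}\gamma'\beta$ centralises $\fo$. We may take for $G_1$ the normal closure of $G_*$ in $G'$.
\end{proof}

Write $G'=G_1G_2$ as an almost direct product of connected $\QQ$-groups. The Hodge structure normalises both factors. Let $\fB_1$ be the algebra spanned by $G_1(\QQ)$. The next lemma allows us to split off $G_1$ at polynomial cost.

\begin{lemma}\label{split}
We have $\Delta(\fB_1)\prec2d$. Furthermore, $\Gamma'$ has a subgroup of index $\prec2d$ which is contained in the direct product of $G_1\cap\Gamma(3)$ and $G_2\cap\Gamma(3)$.
\end{lemma}

\begin{proof}
Write $\gamma\in\Gamma'$ as $\gamma_1\gamma_2$ with $\gamma_i\in G_i(\bar\QQ)$. Since $G_1(\ZZ)G_2(\ZZ)$ has finite index in $G'(\ZZ)$, the eigenvalues of $\gamma_1$ and $\gamma_2$ are algebraic integers. Let $V_i$ be the $G_1$-isotypic components of $H_{\bar\QQ}$, and put $P=P_{\fB_1}$. This is a map of $\fB_1$-bimodules. So $P(\gamma)=\gamma_1P(\gamma_2)$, and $P(\gamma_2)$ acts on $V_i$ as the scalar $\tr(\gamma_2|V_i)/\dim V_i$. For $\gamma'\in\Gamma'$ we get
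$$\tr\bigl(P(\gamma)\gamma'\bigr)=\sum_i\frac{\tr(\gamma_2|V_i)\,\tr(\gamma_1\gamma'|V_i)}{\dim V_i}\ \in\ \frac{1}{(2g)!}\ZZ,$$
because the left side is rational and the traces on the right are algebraic integers. Thus $(2g)!\,P$ maps $\ZZ[\Gamma']$ into its dual lattice. The orthogonal projection onto $\QQ[\Gamma']$ maps $\End(H)$ into the same dual lattice, and $P$ factors through this projection. Hence the denominator of $P$ divides $(2g)!\,(\disc\ZZ[\Gamma'])^2$. This proves the first assertion.

Let $\fb=\fB_1\cap\End(H)$, and let $\fz$ be its centre. Lemma \ref{centraliser}, applied to $\fB_1$ and $\fB_1^c$, gives $\disc\fz\prec2d$. Hence $|\Pic\fz|\prec2d$. Take a basis $(a_i)$ of $\fb$, and a multiple $m\prec2d$ of $\Delta(\fB_1)$ such that $ma_i^*\in\fb$ for all $i$. Passing to a subgroup of index $\prec2d$, we consider only elements $\gamma\equiv1\bmod m^2$.

Conjugation by $\gamma$ preserves $\fb$, and fixes $\fz$ pointwise because $G'$ is connected. Put
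$$I_\gamma=\{x\in\fb:\ \gamma y\gamma^{-1}x=xy\text{ for all }y\in\fb\}.$$
At every prime $p$, this $\fz$-module is generated by a unit of $\fb\otimes\ZZ_p$. For $p\nmid m$ this is the Skolem--Noether theorem for Azumaya algebras. For $p\mid m$ we may use $\sum\gamma a_i\gamma^{-1}a_i^*$, which by \eqref{casimir} lies in $I_\gamma\cap(1+m\fb)$. Therefore $\gamma\mapsto I_\gamma$ defines a homomorphism to $\Pic\fz$. For $\gamma$ in its kernel there is $x\in\fb^\times$, unique up to $\fz^\times$, such that $x^{-1}\gamma$ centralises $\fB_1$.

The element $x^\dagger x$ is then a $\dagger$-fixed unit of $\fz$. The group of such units, modulo those of the form $z^\dagger z$, has bounded order. So on a further subgroup of bounded index we may choose $x$ with $x^\dagger x=1$, and on another one we may choose $x\in\Gamma(3)$.

Now $x=\gamma_1z$ with $z$ central in $\fB_1\otimes\bar\QQ$, and $\Nrd\gamma_1=1$ as $G_1$ is semisimple. The unit $\Nrd x$ has all absolute values $1$, so it is a root of unity. Hence $z$ has finite order, and a power of $x$ lies in $G_1$. By neatness $x\in G_1$. The element $x^{-1}\gamma$ is neat and centralises $G_1$, so it lies in $G_2$. Finally, $G_1\cap G_2\cap\Gamma(3)$ is trivial, so the product is direct.
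\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction}, it suffices to prove $\disc\fo\prec2d$ when $A$ is principally polarised with level $3$ structure. We argue by induction on $\dim G$. If $G$ is trivial, then $\fo=\End(H)$ has discriminant $1$.

Otherwise apply Proposition \ref{hull} and Lemma \ref{split}. After passing to a curve of degree $\prec2d$ over $\PP^1$, every $\gamma\in\Gamma$ factors uniquely as $\gamma_1\gamma_2$ with $\gamma_i\in G_i\cap\Gamma(3)$. The period map takes values in the $G'(\RR)^+$-orbit of the Hodge structure at the base point. This orbit is a product $\cD_1\times\cD_2$ of Hermitian symmetric domains, where $\cD_i$ is the orbit under $G_i(\RR)^+$. The projection of the period map to $\cD_2$ is holomorphic and equivariant for $\gamma\mapsto\gamma_2$. It therefore defines another principally polarised abelian scheme with level $3$ structure over the same curve. Its lattice is $H$ and its monodromy group is $\Gamma_2=\{\gamma_2:\gamma\in\Gamma\}$.

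The Zariski closure of $\Gamma_2$ is isogenous to $G/(G\cap G_1)$, so it has smaller dimension than $G$. By induction and Lemma \ref{centraliser}, we have $\Delta(\QQ[\Gamma_2])\prec2d$. Since $\fo$ commutes with both $\Gamma$ and $G_1$,
$$\fo_\QQ=\fB_1^c\cap\QQ[\Gamma_2]^c .$$
The algebras $\fB_1$ and $\QQ[\Gamma_2]$ commute, so Lemmas \ref{centraliser} and \ref{split} give $\disc\fo\prec2d$. The induction has at most $2g^2+g$ steps, so the exponent depends only on $g$.
\end{proof}

To deduce Theorems \ref{coleman} and \ref{tate}, we must pass from monodromy to homomorphisms. The following lemma is essentially contained in \cite[\S4.4]{Del71}. We include a short proof.

\begin{lemma}\label{nonunitary}
\leavevmode
\begin{enumerate}
\item If $A$ is non-unitary, then $\Hom_K(A,A')=\Hom_{\pi_1(B^\circ)}(H,H')$ for every abelian scheme $A'$ over $B^\circ$ with lattice $H'$.
\item Suppose each simple factor of $A_{\bar K}$ either fails to have potentially good reduction at some place, or is non-isotrivial of dimension at most $3$. Then $A$ is non-unitary.
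\end{enumerate}
\end{lemma}

\begin{proof}
The equivariant homomorphisms form a constant Hodge structure, whose integral classes of type $(0,0)$ are the elements of $\Hom_K(A,A')$. Suppose it contained a non-zero element of type $(-1,1)$. The image of its adjoint would be a flat subspace of $H_\CC$ of a single Hodge type. The polarisation gives an invariant definite Hermitian form on such a subspace. This proves (1).

Being non-unitary is unaffected by isogenies and finite extensions of $K$. So in (2) we may assume that $A$ is absolutely simple and has a level $3$ structure. The centre of $\End_\Gamma(H_\QQ)$ has type $(0,0)$, so it is a totally real or CM field. Hence the irreducible constituents of $H_\CC$ are Galois conjugate. At a place of bad reduction there is a non-trivial unipotent monodromy element. It acts non-trivially on every constituent, so none is unitary.

In the remaining case $\Gamma$ is infinite, so some constituent is not unitary, and all have dimension at least $2$. Let $V$ be the sum of the unitary constituents. The group $G(\RR)^+$ acts on $V$ through its compact factors, which commute with the Hodge structure. So the two Hodge components of $V$ are complex conjugate subrepresentations. If $V\ne0$ and $g\le3$, then $H_\CC$ has exactly three constituents, two of them unitary. The third has multiplicity one and is self-conjugate, so the same holds for all three. This is absurd, as the first two are conjugate to each other.
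\end{proof}

\begin{proof}[Proof of Theorem \ref{coleman}]
All endomorphisms of $A$ are defined over $K(A[3])$ \cite{Sil}, which has bounded degree over $K$. Apply Theorem \ref{main} and Lemma \ref{nonunitary} over this field. The last assertion holds because there are only finitely many orders of bounded rank and discriminant in semisimple $\QQ$-algebras, up to isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
For (1), regard $H$ and $H'$ as lattices in one $\QQ[\Gamma]$-module. Let $\mathcal M$ be a maximal order containing $\ZZ[\Gamma]$. By Theorem \ref{main}, the indices of $H$ in $\mathcal MH$ and of $H'$ in $\mathcal MH'$ are $\prec2d$. Moreover $\mathcal M$ is Morita equivalent to a product of maximal orders of discriminant $\prec2d$ in division algebras. Over each of these, a lattice of bounded rank is a direct sum of ideals, so by Minkowski's bound it has a free sublattice of index $\prec2d$. It follows that there is an equivariant injection $H\to H'$ of index $\prec2d$. By Lemma \ref{nonunitary} it comes from a $K$-isogeny.

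For (2), let $\Gamma$ now be the monodromy group of $A\times A'$, and $(a_i)$ a basis of $\ZZ[\Gamma]$. By Theorem \ref{main} there is a positive integer $n\prec2d$ with $na_i^*\in\ZZ[\Gamma]$ for all $i$. Let $l>n$ be prime. By \eqref{casimir} the algebra $\ZZ[\Gamma]\otimes\FF_l$ is separable, so $A[l]$ is semisimple. Suppose $x:H\to H'$ is equivariant modulo $l$. Then $\sum a_ix(na_i^*)$ is equivariant and congruent to $nx$ modulo $l$. By Lemma \ref{nonunitary} it lies in $\Hom_K(A,A')$. Thus the natural injection $\Hom_K(A,A')\otimes\FF_l\to\Hom_{G_K}(A[l],A'[l])$ is surjective.

The final assertions follow, since a homomorphism which is bijective on $l$-torsion is an isogeny, and a finite semisimple module is irreducible exactly when its endomorphism ring is a field.
\end{proof}

\end{document}
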